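\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\KL}{\mathcal{K}\ell}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bF}{\mathbf{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
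\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{The exponent $4/3$ for algebraic twists of $\GL_3\times\GL_2$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving in sums of $\GL_3\times\GL_2$ Rankin--Selberg coefficients against trace functions modulo a prime $q$ from length $q^{8/3+\eta}$ on, and we deduce the bound $q^{4/3+\eps}$ for the twisted $L$-functions on the critical line. The previous exponents, due to Sharma and to Lin, Michel and Sawin, were $11/4$ and $23/16$. We need no hypothesis on the monodromy group or the slopes of the sheaf.
\end{abstract}

\maketitle
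\tableofcontents

\section{Introduction}

The starting point of this paper is a theorem of Lin, Michel and Sawin \cite{LMS}, which extends work of Sharma \cite{Sh} from Dirichlet characters to trace functions.

Let $\varphi$ be a Hecke--Maass cusp form for $\SL_3(\Zz)$ with coefficients $\lambda(r,n)$, and let $f$ be a holomorphic or Maass Hecke cusp form for $\SL_2(\Zz)$ with eigenvalues $\lambda_f(n)$. Let $q$ be a prime, and let $K$ be the trace function of a geometrically irreducible middle extension sheaf $\mcF$ on $\Aa^1_{\Fq}$, pure of weight $0$, of conductor $C(\mcF)$. The series
$$L(\varphi\times f\times K,s)=\sum_{(nr,q)=1}\frac{\lambda(r,n)\lambda_f(n)K(nr^2)}{(nr^2)^s}$$
is entire, and its convexity exponent in $q$ is $3/2$. Its size is governed by the sums
$$S(K,X)=\sum_{r,n\geq1}\lambda(r,n)\lambda_f(n)K(nr^2)V\Big(\frac{nr^2}X\Big),$$
where $V$ is smooth, supported in $[1,2]$, and satisfies for some $Z\geq1$
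\begin{equation}\label{V}
V^{(j)}(x)\ll_j Z^j\qquad(j\geq0).
\end{equation}
The trivial bound is $O(X)$. For $Z=1$ and $q^{11/4}<X<q^{93/28}$, Theorem 1.1 of \cite{LMS} gives
\begin{equation}\label{old}
S(K,X)\ll q^{\eps}\big(X^{3/4}q^{11/16}+X^{23/32}q^{99/128}+Xq^{-1/8}\big),
\end{equation}
which corresponds to the subconvex exponent $3/2-1/16$. It assumes that $\mcF$ is Fourier, that its monodromy group is unrelated to that of the Kloosterman sheaf $\KL_2$ (condition (MO)), and that it has no slope $1/2$ at $\infty$ (condition (SL)).

Our main result sharpens \eqref{old} throughout its range and removes all three assumptions.

\begin{theorem}\label{main}
There is an absolute constant $B$ such that, for $K$ and $V$ as above, $1\leq X\leq q^{10/3}$ and $\eps>0$,
$$S(K,X)\ll Z^Bq^\eps\big(X^{1/2}q^{4/3}+Xq^{-1/4}\big).$$
The implied constant depends on $\eps,\varphi,f,C(\mcF)$ and the constants in \eqref{V}. In particular
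$$S(K,q^3)\ll Z^Bq^{3-1/6+\eps}.$$
\end{theorem}

\begin{corollary}\label{cor}
Suppose that $\mcF$ is not geometrically isomorphic to a multiplicative translate of $\KL_6$. Then for $\Re s=1/2$ and some absolute constant $B'$,
$$L(\varphi\times f\times K,s)\ll_{\eps,\varphi,f,C(\mcF)}|s|^{B'}q^{4/3+\eps}.$$
This applies in particular to every Dirichlet character $K=\chi$ modulo $q$.
\end{corollary}

\begin{remark}
(1) For fixed $V$ the theorem saves a power of $q$ when $X\geq q^{8/3+\eta}$, whereas \eqref{old} needs $X\geq q^{11/4+\eta}$. It covers additive characters, $\KL_2$ and the products of symmetric powers of translates of $\KL_2$, which \cite[Theorem 1.1]{LMS} excludes.

(2) For prime $q$ and general $\varphi$ we know of no earlier saving larger than $1/16$, even when $K=\chi$; see \cite{HX} for a hybrid version. Munshi's method \cite{Mu} gives the saving $3/20$ in the $t$-aspect \cite{LS} and in the depth aspect \cite{KMS}; see also \cite{LM} for composite moduli. For self-dual $\varphi$, quadratic $\chi$ and $s=1/2$, Blomer \cite{Bl} has the stronger bound $q^{5/4+\eps}$, which relies on positivity.

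(3) We do not reach the length $q^{5/2}$, which is needed to pass the level of distribution $2/7$ in arithmetic progressions \cite[\S9]{LMS}. Nor have we optimised $B$, so the bound of \cite{LMS} may remain preferable when $Z$ is a sizeable power of $q$.
\end{remark}

\subsection{Principle of the proof}
Take $X=q^3$ and $Z=1$. In place of a delta symbol we use the Rankin--Selberg period, thickened to a Poincar\'e series on the Iwahori subgroup of level $q$ in $\SL_3(\Zz)$. This subgroup has index about $q^3$, and Cauchy--Schwarz on its quotient recovers the convexity bound. With an amplifier supported on primes $\ell\sim L$, the diagonal contributes $Xq^3/L$ to $|S|^2$; the corresponding gain in \cite{LMS} is $L^{1/2}$. The idea of amplifying such a period on the larger group comes from Nelson \cite{Ne}, Marshall \cite{Ma} and Hu--Nelson \cite{HN}.

The off-diagonal terms are indexed by about $L^4$ quadruples $(\ell,\ell',k,k')$. Each is a bilinear form
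$$\sum_{m,m'}\lambda_f(m)\lambda_f(m')\,\mcC(m,m')$$
over a lattice of index $|\ell\ell'-kk'|$, where $\mcC$ is essentially the correlation sum of \cite{LMS}, normalised to have size $q^{-1/2}$. In \cite{LMS} it is estimated pointwise. We regard it as a $q\times q$ matrix and show that, after $O(1)$ products of trace functions are removed, its operator norm is $O(q^\eps)$. This gains a further $q^{1/2}$. The products are handled through the automorphy of $f$, by a mean square variant of the argument of Fouvry, Kowalski and Michel \cite{FKM}. The outcome is
$$|S|^2\ll Xq^{3+\eps}\Big(\frac1L+\frac{L^2}q\Big),$$
and we take $L\approx q^{1/3}$.

\section{Background on automorphic forms and sheaves}

Fix a small $\eps>0$ and put $R=Z^2q^\eps$. We write $A\lesssim A'$ for $A\ll R^{O(1)}A'$ with an absolute exponent, and we call negligible a quantity which is $O_j(q^{-j})$ for all $j$. In view of the trivial bound we may assume that $q$ is large and $R\leq q^{1/100}$. We put $e_q(x)=e(x/q)$ and
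$$\Kl_2(x)=q^{-1/2}\sum_{y\in\Fq^\times}e_q(y+x/y)\qquad(x\in\Fq),$$
so that $\Kl_2(0)=-q^{-1/2}$.

\subsection{Hecke eigenvalues}
The letters $\ell,\ell'$ denote primes in $[L,2L)$. We use
\begin{equation}\label{RS}
\sum_{nr^2\leq x}|\lambda(r,n)|^2\ll x,\quad \sum_{n\leq x}\lambda_f(n)^2\ll x,\quad \sum_{n\leq x}\lambda_f(n)^8\ll x^{1+\eps},\quad \sum_\ell|\lambda(\ell,1)|^2\asymp\frac L{\log L}.
\end{equation}
The first three come from Rankin--Selberg theory, applied in the third case to $\Sym^4f$ \cite{Ki}. For the last see \cite{LWY}. The Hecke relation
$$\lambda(\ell,1)\lambda(r,n)=\lambda(\ell r,n)+\lambda(r/\ell,\ell n)+\lambda(r,n/\ell)$$
of \cite[\S6.4]{Go}, together with the one for $\lambda_f$, gives
\begin{equation}\label{hecke}
\sum_{r,n}\lambda(\ell r,n)\lambda_f(n)K(nr^2)V\Big(\frac{nr^2}X\Big)=\lambda(\ell,1)S(K,X)-\lambda_f(\ell)S(K(\ell\,\cdot),X/\ell).
\end{equation}

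\subsection{An oldform on $\GL_3$}
Let $G=\SL_3(\Rr)\simeq\PGL_3(\Rr)$ and $\Gamma=\SL_3(\Zz)$, and let $N$ be the upper triangular unipotent group. For $r\geq1$ and $n\neq0$,
$$\int_{N(\Zz)\backslash N(\Rr)}\varphi(ug)e(-nu_{12}-ru_{23})\,du=\frac{\lambda(r,|n|)}{r|n|}W_\varphi(\diag(rn,r,1)g),$$
where $W_\varphi$ is the spherical Whittaker function. A \emph{flag} $\sigma$ is a point of $\Pp^2(\Fq)$ with a line through it; $\Gamma$ acts on column vectors. The stabiliser of $\sigma_0=(\langle e_3\rangle,\langle e_2,e_3\rangle)$ is the group $I$ of matrices which are lower triangular modulo $q$. For functions of $(g,\sigma)$ invariant under the diagonal action of $\Gamma$, inner products are taken with respect to $\int_{\Gamma\backslash G}\sum_\sigma$.

\begin{lemma}\label{oldform}
There is a bounded $\Gamma$-invariant function $\phi(g,\sigma)$ such that $\|\phi\|\ll q$ and
$$\int_{N(q\Zz)\backslash N(\Rr)}\phi(ug,\sigma_0)e_q(-nu_{12}-ru_{23})\,du=q^3\frac{\lambda(r,|n|)}{r|n|}W_\varphi\Big(\diag\Big(\frac{rn}{q^2},\frac rq,1\Big)g\Big).$$
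\end{lemma}

\begin{proof}
Let $\varpi=\diag(1/q,1,q)$. The function $\varphi(\varpi g)$ is invariant under $\{\gamma\in I:q^2\mid\gamma_{13}\}$, whose cosets in $I$ are represented by the elementary matrices $n_{13}(qj)$, $j\bmod q$. Its orthogonal projection to the $I$-invariant functions is
$$\phi(g,\sigma_0):=\frac1q\sum_{j\bmod q}\varphi(n_{13}(j/q)\varpi g),$$
which has the stated coefficients. With respect to probability measures its squared norm is $q^{-1}\sum_j\langle\varphi(n_{13}(j/q)\,\cdot),\varphi\rangle$. For $j\not\equiv0$ we have $n_{13}(j/q)\in\Gamma\varpi\Gamma$. This double coset has degree $\asymp q^4$ and acts on $\varphi$ by $q^2|\lambda(1,q)|^2-q^2-q-1\ll q^3$. So each term with $j\not\equiv0$ is $O(1/q)$, and the squared norm is $O(1/q)$. Finally $[\Gamma:I]\asymp q^3$.
\end{proof}

\subsection{Oldforms on $\GL_2$}\label{secGL2}
Write $\ba(y)=\diag(y,1)$ and $\bn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. By the theory of the Kirillov model, every function in $C_c^\infty(\Rr^\times)$ has the form $W(\ba(y))$ for a smooth Whittaker function $W$ in the representation of $\PGL_2(\Rr)$ attached to $f$. The function
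$$F(h)=\sum_{m\neq0}\lambda_f(|m|)|m|^{-1/2}W(\ba(m)h)$$
is then a smooth cusp form of level one. We shall prescribe $W(\ba(y))$ with support in a fixed compact set and with $j$-th derivative $\lesssim_jZ^j$. The Lie algebra acts in the Kirillov model by differential operators of order at most $2$, so the $j$-th Sobolev norm of $W$ is $\lesssim_jZ^{2j}$. Since $f$ is tempered at infinity, the standard Sobolev bounds \cite[\S\S2.4, 3.2]{MV} give
\begin{equation}\label{Wbound}
F(h)\lesssim1,\qquad W(\ba(y)\kappa)\lesssim_j|y|^{1/2-\eps}(1+|y|/Z^2)^{-j}\qquad(\kappa\in\SO_2),
\end{equation}
and each derivative of $F$ or $W$ costs a factor $Z^2$.

For $h\in\SL_2(\Rr)$ with rows $h_1,h_2$ we put
$$M(h)=q|h_2|^2,\qquad\alpha_m(h)=\lambda_f(|m|)|m|^{-1/2}W(\ba(m/q)h),\qquad\alpha_0(h)=0.$$
Replacing $h$ by $\bn(q\vartheta)h$ multiplies $\alpha_m(h)$ by $e(m\vartheta)$ and leaves $M(h)$ unchanged. For $z\in\Pp^1(\Fq)$ define $\bF(h,z)=F(\ba(1/q)\gamma^{-1}h)$, where $\gamma\in\SL_2(\Zz)$ sends $0$ to $z$. Then $\bF(\gamma h,\gamma z)=\bF(h,z)$ for all $\gamma\in\SL_2(\Zz)$, and
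\begin{equation}\label{fexp}
\bF(h,z)=\sum_m\alpha_m(h)e_q(-mz)\quad(z\in\Fq),\qquad\bF(h,\infty)=F(\ba(q)h).
\end{equation}
If $M=M(h)\leq q^2$, then $\alpha_m\lesssim_j|\lambda_f(|m|)|M^{-1/2}(1+|m|/(Z^2M))^{-j}$, and
\begin{equation}\label{alpha}
\sum_m|\alpha_m|^2\lesssim1,\qquad\sum_{x\bmod q}\Big|\sum_{m\equiv x\,(q)}\alpha_m\Big|^2\lesssim1,\qquad\sum_{m\equiv x\,(q)}|\alpha_m|^2\lesssim q^{-3/4}+M^{-3/4}.
\end{equation}
The second bound is Parseval's identity applied to \eqref{fexp}. The third follows from H\"older's inequality and the eighth moment in \eqref{RS}.

\subsection{Sheaves}\label{secsheaves}
By a \emph{trace function modulo $q$} we mean that of a geometrically irreducible middle extension sheaf on $\Aa^1_{\Fq}$, pure of weight $0$, with conductor bounded in terms of $C(\mcF)$. By Deligne's theorem \cite{De}, two of them have correlation $O(q^{1/2})$ unless the sheaves are geometrically isomorphic.

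In higher dimension we use the notion of complexity of \cite{QST}, through the following facts from \cite[\S\S6--7]{QST}. Bounded complexity is preserved by the six operations for maps of bounded degree, and by passing to cohomology sheaves or to irreducible constituents. A sheaf of bounded complexity has stalks of bounded dimension and is lisse outside a hypersurface of bounded degree. On a line, bounded complexity is equivalent to bounded conductor.

\section{First transformations}

If $\mcF$ is geometrically constant, a contour shift gives $S(K,X)\lesssim X^{1/2}$, so we exclude this case. By \eqref{RS} and H\"older's inequality the terms with $q\mid nr$ contribute $\lesssim Xq^{-3/8}$, so we set $K(0)=0$. We may assume $X\geq q^{8/3}$. Since $\ov K$ is also a trace function, it is enough to bound $S(\ov K,X)$.

Choose $y_0,\tau_0>0$ with $W_\varphi(\diag(\tau_0^{-3/2}\ba(y_0),1))\neq0$. After a fixed partition of unity and a bounded rescaling of $X$, we may assume that $V$ is supported in a small fixed neighbourhood of $y_0$. We put
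\begin{equation}\label{param}
L=\min(q^{1/3-\eps},q^{7/2}/X),\qquad Y=(X/q)^{1/2},\qquad T_\ell=(\ell Y/q)^{2/3},\qquad T=T_L,\qquad\beta_\ell=\lambda(\ell,1).
\end{equation}
Thus $L\gg q^{1/6}$ and $T^3=L^2X/q^3\leq q^{5/6}$.

\subsection{Test functions}
Let $\Omega$ be the indicator function of the set of $w\in\Rr^3$ which make an angle at most $R^{-2}$ with $(0,0,1)$ and whose length lies in a small fixed neighbourhood of $\tau_0$. For $h\in\GL_2(\Rr)$ put
$$W_\Omega(h)=\int W_\varphi(\diag(|w|^{-3/2}h,1))\Omega(w)\,dw.$$
On the support of $V$ we have $|W_\Omega(\ba(y))|\asymp R^{-4}$, and we define $W$ as in \S\ref{secGL2} by
$$W_\Omega(\ba(y))\ov{W(\ba(y))}=y^{3/2}V(y),$$
with $W(\ba(y))=0$ elsewhere. Let $\Phi_0$ be a real Schwartz function on $\Rr^2$ whose Fourier transform is supported in the unit disc and equals $1$ near $0$. Let $\Phi(\zeta)=R^2\Phi_0(R(\zeta-(0,1)))$. If $h_\zeta\in\SL_2(\Rr)$ has second row $\zeta$, then for every $j$
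\begin{equation}\label{calV}
\mathcal V(y):=|y|^{-3/2}\int(W_\Omega\ov W)(\ba(y)h_\zeta)\Phi(\zeta)\,d\zeta=V(y)+O_j\big(q^{-j}|y|^{-3/2}(1+|y|)^{-3}\big).
\end{equation}
This follows from \eqref{Wbound} by Taylor expansion at $\zeta=(0,1)$: all moments of $\Phi_0$ of positive order vanish, and each order gains $Z^2/R=q^{-\eps}$.

\subsection{A Poincar\'e series}
Let $w$ be the last row of $g\in G$, and choose $\kappa_w\in\SO_3$ with last row $w/|w|$, measurably in $w$. We write
$$g=\begin{pmatrix}1_2&x\\0&1\end{pmatrix}\begin{pmatrix}|w|^{-1/2}h&0\\0&|w|\end{pmatrix}\kappa_w,\qquad x\in\Rr^2,\ h\in\SL_2(\Rr).$$
Haar measure is $dx\,dh\,dw$. We normalise $dh$ so that it induces Lebesgue measure $dh_2$ on $\bn(\Rr)\backslash\SL_2(\Rr)$. A flag whose point is $(p_1:p_2:1)$ is written $(p,z)$, where $z\in\Pp^1(\Fq)$ is the direction of its line; thus $\sigma_0=(0,0)$. Let $\Gamma_P=\SL_2(\Zz)\ltimes\Zz^2$ be the subgroup of $\Gamma$ with last row $(0,0,1)$. It acts on $x$ and $p$ by affine maps, and on $h$ and $z$ through $\SL_2(\Zz)$.

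For a row vector $\xi\in\Fq^2$ put $\bn_\xi(y)=1+y\binom{\xi_2}{-\xi_1}\xi$, so that $\bn_{(0,r)}(y)=\bn(r^2y)$ and $\bn_{\xi\gamma}(y)=\gamma^{-1}\bn_\xi(y)\gamma$. Define an operator on functions on $\Pp^1(\Fq)$ by
$$(\mathsf K_\xi\psi)(z)=\frac1q\sum_{n,y\in\Fq}K(n)e_q(-ny)\psi(\bn_\xi(-y)z).$$
It acts on the eigenspaces of $\bn_\xi(\Fq)$ by values of $K$. Hence $\|\mathsf K_\xi\|\ll1$ and $\mathsf K_0=0$. Put
\begin{equation}\label{Psi}
\Psi(g,(p,z))=\sum_\ell\beta_\ell\,\Omega\Big(\frac w{T_\ell}\Big)\sum_{\xi\in\Zz^2}(\mathsf K_\xi\bF(h,\cdot))(z)\,\Phi\Big(\frac{\xi h}Y\Big)e_q(\ell\,\xi(x-p)),
\end{equation}
and let $\Psi$ vanish on the remaining flags. This function is $\Gamma_P$-invariant, and we set
$$\Theta(g,\sigma)=\sum_{\gamma\in\Gamma_P\backslash\Gamma}\Psi(\gamma g,\gamma\sigma).$$
The sum is locally finite. As $\bF$ is cuspidal and $|w|\asymp T$, it decreases rapidly on $\Gamma\backslash G$, even with absolute values inserted. This justifies the unfoldings below.

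\begin{lemma}\label{unfold}
We have
$$\langle\phi,\Theta\rangle=\frac{X^{1/2}}q\sum_\ell\ell\,\ov{\beta_\ell}\sum_{r\geq1,\,n\neq0}\lambda(\ell r,|n|)\lambda_f(|n|)\ov{K(nr^2)}\,\mathcal V\Big(\frac{nr^2}X\Big).$$
\end{lemma}

\begin{proof}
Unfold to $\Gamma_P\backslash G$, write $\xi=(0,r)\gamma$ with $r\geq1$ and $\gamma\in\bn(\Zz)\backslash\SL_2(\Zz)$, and unfold again to $N(\Zz)\backslash G$. The term $\xi=(0,r)$ vanishes at $z=\infty$, since $K(0)=0$. The other flags $(p,z)$ form a free $N(\Fq)$-orbit. We are left with the integral over $N(q\Zz)\backslash G$ of $\phi(g,\sigma_0)$ against the conjugate of
$$\sum_{\ell,r,n}\beta_\ell\,\Omega(w/T_\ell)K(nr^2)\alpha_n(h)\Phi(rh_2/Y)e_q(\ell rx_2).$$
Apply Lemma \ref{oldform}. In the remaining integral, with measure $dh_2\,dw$, put $h=\diag(r/Y,Y/r)h_\zeta$ and rescale $w$ by $T_\ell$. This produces the integral in \eqref{calV} at $y=nr^2/X$, with the factor
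$$q^3\,\frac{T_\ell^3\,(Y/r)^2}{\ell r|n|^{3/2}}=\frac{\ell X^{1/2}}q|y|^{-3/2}.\qedhere$$
\end{proof}

The next three sections establish the following bound.

\begin{proposition}\label{norm}
We have $\|\Theta\|^2\lesssim q^2XT^3L$.
\end{proposition}

\section{Opening the square}

We have
$$\|\Theta\|^2=\int_{\Gamma_P\backslash G}\sum_{\gamma\in\Gamma_P\backslash\Gamma}\sum_\sigma\Psi(g,\sigma)\ov{\Psi(\gamma g,\gamma\sigma)}\,dg.$$
The cosets $\gamma$ are indexed by their last rows. Under $\Gamma_P$, each row is equivalent to exactly one of $(0,0,\pm1)$ and $(0,d,a)$, where $d\geq1$ and $a$ is a unit modulo $d$. The row $(0,0,-1)$ contributes nothing, by the support of $\Omega$.

\subsection{The diagonal}
For $\gamma=1$ we apply Parseval's identity in $x-p\in(\Rr/q\Zz)^2$. If $\xi$ is $r$ times a primitive vector, the frequency $\ell\xi$ occurs $O(\log\ell r)$ times in \eqref{Psi}. Also $\sum_z|\mathsf K_\xi\bF|^2\lesssim q$. Unfolding the sum over primitive vectors, we find that the diagonal is
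$$\lesssim q^3T^3\sum_\ell|\beta_\ell|^2\sum_{r\geq1}\log(\ell r)\int|\Phi(r\zeta/Y)|^2d\zeta\lesssim q^3T^3LY^2=q^2XT^3L.$$

\subsection{Fourier expansion of the other terms}
For the row $(0,d,a)$ we take $\gamma=\diag(1,\gamma_0)$ with $\gamma_0=\left(\begin{smallmatrix}a'&*\\d&a\end{smallmatrix}\right)\in\SL_2(\Zz)$. Its stabiliser in $\Gamma_P$ is $U(\Zz)$, where $U$ consists of the matrices $u(b_1,b_2)\in N$ with first row $(1,b_1,b_2)$ and $u_{23}=0$. So the orbit contributes an integral over $U(\Zz)\backslash G$.

Let $x',h',w'$ be the coordinates of $\gamma g$. If $g_2$ is the second row of $g$, then $w'=d\,g_2+aw$. Hence the measure on $U(\Rr)\backslash G$ is $d^{-3}$ times Lebesgue measure in $(w,w')$. If $\theta$ is the angle between $w$ and $w'$, then $|w\wedge w'|=d|w|^{1/2}|h_2|$, and likewise for $h'$. Thus
\begin{equation}\label{h2}
|h_2|\asymp|h_2'|\asymp T^{3/2}\theta/d,\qquad\theta\leq2R^{-2},\qquad M(h),M(h')\leq q^{11/6}.
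\end{equation}
By \eqref{Wbound} and \eqref{fexp}, the values $\bF(h,\infty)$ and $\bF(h',\infty)$ contribute negligibly, and so does the region $M(h)<1/R$. We may therefore assume that $d<q$ and $\theta>1/q$. We may also replace $\bF(h,\cdot)$ by $\sum_m\alpha_m(h)\psi_m$, where $\psi_m(z)=e_q(-mz)$ on $\Fq$ and $\psi_m(\infty)=0$.

Write $\xi=(c,j)$ in \eqref{Psi} and apply Poisson summation to $j$ modulo $q$. Then $\Psi(g,\sigma)$ becomes
\begin{equation}\label{poisson}
\sum_\ell\beta_\ell\,\Omega(w/T_\ell)\sum_{\nu,c,m\in\Zz}\alpha_m(h)J(c)E(\sigma),
\end{equation}
where, with the dependence on the other indices suppressed,
\begin{align*}
J(c)&=e_q(\ell cx_1)\int_\Rr\Phi\Big(\frac{ch_1+jh_2}Y\Big)e_q((\ell x_2-\nu)j)\,dj,\\
E(p,z)&=\frac1q\sum_{j\in\Fq}(\mathsf K_{(c,j)}\psi_m)(z)\,e_q(\nu j-\ell cp_1-\ell jp_2).
\end{align*}
By Fourier inversion, $J(c)$ is $Y/|h_2|$ times the integral of $\widehat\Phi(\omega)e(c(\ell x_1/q+h_1\cdot\omega/Y))$ along the line $h_2\cdot\omega=(\nu-\ell x_2)Y/q$. This gives the first two properties below, and the decay of $\Phi$ gives the third.
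\begin{itemize}
\item[(J1)] $J=0$ unless $|\nu-\ell x_2|\leq Rq|h_2|/Y$.
\item[(J2)] $|h_2|J(c)/Y=\int e(c\vartheta)\,d\mu(\vartheta)$ for a measure $\mu$ of total variation $\lesssim1$.
\item[(J3)] $|h_2|J(c)/Y\lesssim(1+|c|/C_0)^{-2}$, where $C_0=YT^{3/2}=XL/q^2$.
\end{itemize}

Replacing $g$ by $u(b_1,b_2)g$ multiplies $\alpha_m(h)J(c)$ by $e_q((m+\nu c)b_1+\ell cb_2)$. We expand $\Psi(\gamma g,\gamma\sigma)$ in the same way, with primed letters. Since $\gamma u(b)\gamma^{-1}=u(b\gamma_0^{-1})$, integration over $U$ retains the terms with
$$\binom{m'+\nu'c'}{\ell'c'}=\gamma_0\binom{m+\nu c}{\ell c}.$$
With $k=a\ell+d\nu$ and $k'=a'\ell'-d\nu'$, this condition reads
\begin{equation}\label{mm}
dm=\ell'c'-kc,\qquad dm'=k'c'-\ell c.
\end{equation}
The number $\Delta=(\ell\ell'-kk')/d$ is an integer, and \eqref{mm} implies
\begin{equation}\label{cc}
\Delta c=k'm-\ell'm',\qquad\Delta c'=\ell m-km'.
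\end{equation}

We have $dx_2+a=w\cdot w'/|w|^2$ and $a'-dx_2'=w\cdot w'/|w'|^2$. So (J1) and \eqref{h2} give
$$k=\ell\,\frac{w\cdot w'}{|w|^2}+O(L/R),\qquad k'=\ell'\,\frac{w\cdot w'}{|w'|^2}+O(L/R).$$
As $|w'|/|w|$ is close to $(\ell'/\ell)^{2/3}$, it follows that
\begin{equation}\label{ksize}
k/\ell,\ k/\ell',\ k'/\ell,\ k'/\ell'\in(1/2,2).
\end{equation}
The integers $d,\ell,\ell',k,k'$ determine $a\bmod d$, unless $\ell=\ell'$ divides $d$. In that case there are at most $\ell$ values of $a$, and \eqref{ksize} forces $k=k'=\ell$.

Put $\mcC=q^{-2}\sum_\sigma E(\sigma)\ov{E'(\gamma\sigma)}$ and
$$\mcO=\frac{|h_2||h_2'|}{Y^2}\Big|\sum\alpha_m(h)\ov{\alpha_{m'}(h')}J(c)\ov{J'(c')}\,\mcC\Big|,$$
the sum being over the integer solutions $(c,c',m,m')$ of \eqref{mm}. The pairs $(w,w')$ at angle $\asymp\theta$ have measure $O(T^6\theta^2)$, and
$$d^{-3}\,T^6\theta^2\cdot\frac{q^2Y^2}{|h_2||h_2'|}\asymp\frac{qXT^3}d.$$
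There are $O(\log q)$ dyadic ranges of $\theta$. Proposition \ref{norm} is thus reduced to the bound
\begin{equation}\label{goal}
\sum_{d<q}\frac1d\sup_{w,w'}\sum_a\sum_{\ell,\ell',k,k'}|\beta_\ell\beta_{\ell'}|\,\mcO\lesssim qL.
\end{equation}

\subsection{The $q$-sum}\label{secq}
Parseval's identity in $p_2$ and the bound $\|\mathsf K_\xi\|\ll1$ give $\sum_\sigma|E(\sigma)|^2\ll q^2$. Hence $\mcC\ll1$ in all cases. Now suppose that $q\nmid c$, and put
$$H(s,t)=q^{-1/2}\sum_{n\in\Fq^\times}K(n)\Kl_2(sn)\Kl_2(tn),\qquad t=\frac m{c^2},\qquad s=\frac{m+\nu c-\ell cp_2}{c^2}.$$
Conjugating $\bn_{(c,j)}$ to $\bn$ by $\left(\begin{smallmatrix}0&-1/c\\c&j\end{smallmatrix}\right)$, we find
$$(\mathsf K_{(c,j)}\psi_m)(z)=q^{-1/2}e_q(mj/c)\sum_{n\neq0}K(n)\Kl_2(tn)\,e_q\Big(\frac n{c(cz+j)}\Big),$$
with the value $0$ at $z=-j/c$. Therefore
\begin{align*}
E(p,z)&=q^{-1/2}H(s,t)\,e_q\big(-(m+\nu c)z-\ell c(p_1-zp_2)\big)\qquad(z\neq\infty),\\
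E(p,\infty)&=-q^{1/2}H(0,t)\,e_q(-\ell cp_1)\,\delta_{s=0}.
\end{align*}
For $z\neq\infty$ we have $(p,z)=u(z,p_1-zp_2)\cdot((0,p_2),0)$, and $\gamma$ sends $((0,p_2),0)$ to $((0,\gamma_0p_2),0)$. The exponentials therefore cancel in $\mcC$. With $v=dp_2+a$ and $t'=m'/c'^2$ we obtain, for $q\nmid cc'$,
\begin{equation}\label{C}
\mcC=\frac1q\sum_{v\in\Fq^\times}H\Big(\frac{\ell'c'-\ell cv}{dc^2},t\Big)\ov{H\Big(\frac{\ell'c'-\ell cv}{dc'^2v},t'\Big)}+O\big(|H(0,t)H(0,t')|\big).
\end{equation}

We regard $\mcC$ as a function of $(c,c')\in\Fq^2$, and $m,m'$ as the linear forms given by \eqref{mm}. Note that $q\nmid d\ell\ell'kk'$. The next two propositions are proved in \S\ref{secsqrt} and \S\ref{secmean}.

\begin{proposition}\label{qsum}
{\rm(1)} On any line on which $m$ or $m'$ is constant, we have $\mcC\ll q^{-1/2}$ outside $O(1)$ points.

{\rm(2)} If $q\nmid\Delta$, so that $(m,m')$ are coordinates on $\Fq^2$, then
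$$\mcC(m,m')=q^{-1/2}\sum_{i}\epsilon_iK_i(m)\ov{K_i'(m')}+\mcC_0(m,m').$$
Here the sum has $O(1)$ terms, $|\epsilon_i|=1$, the $K_i,K_i'$ are trace functions modulo $q$, and the matrix $\mcC_0$ has operator norm $O(q^\eps)$.
\end{proposition}

\begin{proposition}\label{mean}
Let $K_1$ be a trace function modulo $q$, let $M(h)\leq q^{11/6}$, and let $1\leq D\leq q^{2/3-\eps}$ be an integer. Then
$$\frac1D\sum_{b\bmod D}\Big|\sum_m\alpha_m(h)K_1(m)e\Big(\frac{bm}D\Big)\Big|^2\lesssim q^{1/2}+\frac{q^{7/6}}D.$$
\end{proposition}

\section{Contribution of the terms with $\Delta=0$}

Here $\{k,k'\}=\{\ell,\ell'\}$. We take absolute values and sum over $c$ for fixed $m$. By (J3) and Proposition \ref{qsum}(1), this sum is $\lesssim1+q^{-1/2}C_0$. If $c$ is confined to one class modulo $\ell'$, we may replace $C_0$ by $C_0/L$. There are three cases.

If $\ell=\ell'$, then $m=m'$. By \eqref{alpha} we get $\mcO\lesssim1+q^{-1/2}C_0$. There are at most $(d,\ell)$ values of $a$, and $\sum_{d<q}(d,\ell)/d\ll\log q$.

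If $\ell\neq\ell'$ and $k=\ell$, then $m=m'$, and $m$ determines $c$ modulo $\ell'$. Hence $\mcO\lesssim1+q^{-1/2}C_0/L$.

If $\ell\neq\ell'$ and $k=\ell'$, then $(m,m')=(\ell'j,\ell j)$ for some $j\in\Zz$. An integer $m\neq0$ has $O(\log2|m|)$ prime factors, so
$$\sum_{\ell,\ell',j}|\beta_\ell\beta_{\ell'}\alpha_{\ell'j}(h)\alpha_{\ell j}(h')|\leq\sum_{\ell,\ell',j}\big(|\beta_\ell\alpha_{\ell'j}(h)|^2+|\beta_{\ell'}\alpha_{\ell j}(h')|^2\big)\lesssim L.$$

By \eqref{RS} and \eqref{param}, the total contribution to \eqref{goal} is
\begin{equation}\label{zero}
\lesssim L^2+Lq^{-1/2}C_0=L^2+XL^2q^{-5/2}\ll qL.
\end{equation}

\section{Contribution of the terms with $\Delta\neq0$}

Here $0<|\Delta|\ll L^2\leq q^{2/3-2\eps}$. By \eqref{cc}, the pair $(m,m')$ runs over the lattice $\Lambda$ defined by
$$k'm-\ell'm'\equiv\ell m-km'\equiv0\pmod\Delta.$$
Its annihilator $\Lambda^\perp\subset(\Rr/\Zz)^2$ is generated by $(k',-\ell')/\Delta$ and $(\ell,-k)/\Delta$. The two projections of $\Lambda^\perp$ have orders
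$$D_1=|\Delta|/(\Delta,k',\ell),\qquad D_2=|\Delta|/(\Delta,k,\ell').$$

Since $c$ and $c'$ are linear in $(m,m')$, property (J2) removes $J$ and $J'$ at the cost of additive twists in $m$ and $m'$. These are absorbed by translating $h$ and $h'$. It remains to bound
$$\frac1{|\Lambda^\perp|}\sum_{(\vartheta,\vartheta')\in\Lambda^\perp}\Big|\sum_{m,m'\in\Zz}\alpha_m(h)\ov{\alpha_{m'}(h')}e(m\vartheta+m'\vartheta')\,\mcC(m,m')\Big|.$$
We insert Proposition \ref{qsum}(2). The matrix $\mcC_0$ contributes $\lesssim1$, by the second bound in \eqref{alpha}. To each product we apply Cauchy--Schwarz over $\Lambda^\perp$ and then Proposition \ref{mean} with $D=D_1,D_2$. This gives
$$\mcO\lesssim1+q^{2/3}\Big(\frac1{D_1}+\frac1{D_2}\Big).$$

Fix $d$ and $\ell$. Given $\ell'$ and $\Delta$, the divisor bound leaves $O(q^\eps)$ pairs $(k,k')$. If $D_1\neq|\Delta|$, then $k'=\ell$ by \eqref{ksize}, and $dD_1=|\ell'-k|$. If $D_2\neq|\Delta|$, then $k=\ell'$ and $dD_2=|\ell-k'|$. It follows that
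$$\sum_{\ell',k,k'}\mcO\lesssim L^3+q^{2/3}L\ll q.$$
The same holds with $\ell'$ fixed instead of $\ell$. As $|\beta_\ell\beta_{\ell'}|\leq|\beta_\ell|^2+|\beta_{\ell'}|^2$, these terms contribute $\lesssim qL$ to \eqref{goal}. Together with \eqref{zero}, this proves Proposition \ref{norm}.

\subsection{Bounding $S(K,X)$: conclusion}
We combine Lemma \ref{unfold} with \eqref{calV}, \eqref{hecke} and \eqref{RS}. With $S'=\max_\ell|S(\ov K(\ell\,\cdot),X/\ell)|$, Lemma \ref{oldform} and Proposition \ref{norm} give
$$S(\ov K,X)\lesssim\frac{q\,\|\phi\|\,\|\Theta\|}{X^{1/2}L^2}+S'+1\lesssim\Big(\frac{Xq^3}L\Big)^{1/2}+S'\lesssim X^{1/2}q^{4/3}+Xq^{-1/4}+S'.$$
If $X\leq q^{13/4}$, then $L\geq q^{1/4}$, and the trivial bound $S'\ll X/L$ suffices. If $q^{13/4}<X\ll q^{10/3}$, then $X/\ell\ll q^{19/6}$, and we bound $S'$ by the case just treated. This proves Theorem \ref{main}, subject to Propositions \ref{qsum} and \ref{mean}.

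\section{Square-root cancellation for the $q$-sum}\label{secsqrt}

We now prove Proposition \ref{qsum}. All weights in this section are integers.

\subsection{The sheaves attached to $H$}
Put $\mcK_t=[\times t]^*\KL_2$. Let $\mathsf R$ be the set of $\rho\in\ov{\mathbf F}_q$ such that $[x\mapsto x^2]^*\mcF\otimes\mathcal L_{\psi(2\rho x)}$ has a slope $<1$ at $\infty$, where $\psi=e_q$. Then $\mathsf R=-\mathsf R$ has $O(1)$ elements, and it has a non-zero element if $\mcF$ has a slope $1/2$ at $\infty$ \cite[8.5.7]{Ka1}.

Call $t\in\ov{\mathbf F}_q^{\,\times}$ \emph{ordinary} if $\sqrt t\notin\mathsf R$ and $\Sym^2\mcK_t$ is not a geometric constituent of $\mcF\otimes\mcF^\vee$. The sheaves $\Sym^2\mcK_t$ are irreducible and pairwise non-isomorphic, so all but $O(1)$ values of $t$ are ordinary.

Let $t$ be ordinary. By Schur's lemma $\mcF\otimes\mcK_t$ is geometrically irreducible. It is not isomorphic to any $\mcK_s$: otherwise $\mcF$ would have rank one, comparison of the adjoint sheaves would give $s=t$, and $\mcF$ would be constant. So the sum $H(s,t)$ has cohomology only in degree $1$, for every $s$. Thus, over the ordinary $t$, the function $-H$ is the trace function of a sheaf $\mathcal R$ of bounded complexity and of weights $\leq0$. Moreover $H(0,t)\ll q^{-1/2}$.

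For fixed $t$, the restriction of $\mathcal R$ to $s\in\Gm$ is a convolution with compact supports. It is an extension of the middle convolution $\mcH_t$, which is pure of weight $0$, by a lisse sheaf of weights $\leq-1$. As $\KL_2$ is invertible for middle convolution, $\mcH_t$ is a geometrically irreducible middle extension; see \cite[Chapters 2, 3 and 8]{Ka2}. After the substitution $s=\beta/v$, this is the sheaf $\mathcal Z$ of \cite[\S8]{LMS}.

\begin{lemma}\label{sing}
Let $t$ be ordinary. The singularities of $\mcH_t$ in $\Gm$ are the points $(\sqrt t+\rho)^2$, $\rho\in\mathsf R$. If $\mathsf R\subset\{0\}$, then $\mcH_t$ is ramified at $\infty$.
\end{lemma}

\begin{proof}
A point $s\in\Gm$ is singular exactly when the stalk of $\mathcal R$ has smaller dimension than the generic one. By the Euler--Poincar\'e formula, this happens exactly when the Swan conductor of $\mcF\otimes\mcK_t\otimes\mcK_s$ at $\infty$ drops. After pull-back by $x\mapsto x^2$, wild inertia acts on $\mcK_t$ through $\mathcal L_{\psi(\pm2\sqrt t\,x)}$ \cite[10.4.5]{Ka1}. So the condition is $\pm\sqrt s\pm\sqrt t\in\mathsf R$.

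If $\mathsf R\subset\{0\}$, then the non-constant sheaf $\mcF$ has no slope $1/2$ at $\infty$. Under this hypothesis \cite[Lemma 8.7]{LMS} states that the convolution is ramified at $v=0$, that is, at $s=\infty$. Its proof is geometric and applies to all $t\in\ov{\mathbf F}_q^{\,\times}$.
\end{proof}

\subsection{Pointwise bounds}\label{secpoint}
Suppose that $cc'\neq0$ and that $t,t'$ are ordinary. The first arguments $s,s'$ of the two factors in \eqref{C} are M\"obius functions of $v$. They vanish at the same point, and they satisfy
$$\frac{\ell'c'}{c^2s}-\frac{\ell c}{c'^2s'}=d.$$
By Deligne's theorem, the cohomology attached to the $v$-sum has weights $\leq1$, unless $s^*\mcH_t$ and $s'^*\mcH_{t'}$ are geometrically isomorphic. In that case their singularities match. Lemma \ref{sing} then gives
\begin{equation}\label{bad}
\frac{\ell'c'}{(\sqrt m+\rho c)^2}-\frac{\ell c}{(\sqrt{m'}+\rho'c')^2}=d
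\end{equation}
for some $\rho,\rho'\in\mathsf R\cup\{\infty\}$ with $\rho\neq0$. A term with an infinite parameter is read as $0$.

Consider a line on which $m$ or $m'$ is a non-zero constant. Since $kk'\neq0$, the ratio $c'/c$ has a finite non-zero limit at infinity on this line. On every branch at infinity, the first term of \eqref{bad} tends to $0$, and so does the second if $\rho'\neq0$. If $\rho'=0$, then $-\ell c/m'=d\ell c/(\ell c-k'c')$, which does not tend to $d$. So \eqref{bad} holds identically on no branch, and it has $O(1)$ solutions on the line. The line also contains only $O(1)$ points where $cc'=0$, or where $m/c^2$ or $m'/c'^2$ takes a non-zero value which is not ordinary.

We have thus found a constructible set $\Sigma\subset\Aa^2$ of bounded degree, defined over $\Fq$ and containing $\{cc'=0\}$, with two properties. It meets each line on which $m$ or $m'$ is constant in $O(1)$ points. Outside $\Sigma\cup\{mm'=0\}$ we have
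\begin{equation}\label{CG}
\mcC=q^{-1/2}(G_0-G_1+G_2)+O(1/q),
\end{equation}
where $G_i$ is the trace function of the $i$-th cohomology sheaf of the $v$-sum, twisted by $1/2$. These sheaves have bounded complexity and weights $\leq0$, and we extend them by zero.

Finally, suppose that $m=0$ and $c\neq0$. Plancherel's formula gives $\sum_s|H(s,0)|^2\ll1$, and $H(0,0)\ll q^{-1/2}$. The formulas of \S\ref{secq} then give $\sum_\sigma|E(\sigma)|^2\ll q$, whence $\mcC\ll q^{-1/2}$. The case $m'=0$ is symmetric. This proves part (1).

\subsection{Operator norms}
The next lemma is in the spirit of Tao's algebraic regularity lemma \cite{Ta}.

\begin{lemma}\label{opnorm}
Let $G$ be the trace function of a sheaf $\mcG$ on $\Aa^2_{\Fq}$ of bounded complexity and of weights $\leq0$. Then $G(x,y)$ is a sum of $O(1)$ products $\epsilon_iK_i(x)\ov{K_i'(y)}$, with $|\epsilon_i|=1$ and $K_i,K_i'$ trace functions modulo $q$, and of a matrix of operator norm $O(q^{1/2+\eps})$.
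\end{lemma}

\begin{proof}
Restrict $\mcG$ to the complement of a curve of bounded degree on which it is lisse, and pass to its arithmetically irreducible constituents. The values on the curve and the constituents of negative weight have Hilbert--Schmidt norm $O(q^{1/2})$. A constituent which is not geometrically irreducible is induced from an extension of $\Fq$, so its trace function over $\Fq$ vanishes. If a constituent is geometrically an external product, restriction to suitable rational lines shows that both factors have models over $\Fq$ of weight $0$ and bounded conductor. These constituents give the products in the statement.

It remains to treat a lisse, geometrically irreducible $\mcG$ of weight $0$, extended by zero, which is not an external product. We show by induction on $j\geq1$ that every such sheaf satisfies $\|G\|\ll_jq^{1/2+2^{-j}}$, with a constant depending on its complexity. The case $j=1$ is trivial.

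For any sheaf $\mcB$ on the line over $\ov{\mathbf F}_q$,
\begin{equation}\label{H2}
H^2_c(\Aa^1,\mcG|_{\{x\}\times\Aa^1}\otimes\mcB)=0\quad\text{for all but finitely many }x,
\end{equation}
and the same holds with the coordinates exchanged. Indeed, we may suppose $\mcB$ generically irreducible. If \eqref{H2} failed, $\mcA=R^2\mathrm{pr}_{1!}(\mcG\otimes\mathrm{pr}_2^*\mcB)$ would be generically non-zero. Adjunction would then give a non-zero map $\mcG\to\mcA\boxtimes\mcB^\vee$ on a dense open set, and $\mcG$ would be an external product.

By the trace formula and Deligne's theorem, the matrix $GG^*$ has the form
\begin{equation}\label{GG}
GG^*=qG''-q^{1/2}G',
\end{equation}
where $G''$ and $G'$ come from $H^2_c$ and $H^1_c$. They are trace functions of sheaves $\mcG''$, $\mcG'$ of bounded complexity and weights $\leq0$. By \eqref{H2}, the restriction of $\mcG''$ to any horizontal or vertical line is punctual, so it is supported on $O(1)$ points. Hence $\|G''\|\ll1$.

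We claim that no generic constituent of $\mcG'$ of weight $0$ is an external product $\mcA\boxtimes\mcB^\vee$. Suppose that one is. We may take $\mcA,\mcB$ pure of weight $0$ over a finite field. Let $t_\mcA,t_\mcB$ be their trace functions over an extension with $Q$ elements, and let $Q\to\infty$. The sum $\langle G't_\mcB,t_\mcA\rangle$ is not $o(Q^2)$, because it has a non-zero $H^4_c$ of weight $4$. On the other hand \eqref{H2} gives $\|G^*t_\mcA\|_2,\|G^*t_\mcB\|_2\ll Q$. So \eqref{GG} over this extension gives $\langle G't_\mcB,t_\mcA\rangle\ll Q^{3/2}$, a contradiction.

The first paragraph and the induction hypothesis now give $\|G'\|\ll q^{1/2+2^{-j}}$. By \eqref{GG} we conclude that $\|G\|^2\ll q^{1+2^{-j}}$.
\end{proof}

Suppose now that $q\nmid\Delta$. By \S\ref{secpoint}, the matrix $\mcC-q^{-1/2}(G_0-G_1+G_2)$ has entries $O(1)$ on $\Sigma$, entries $O(q^{-1/2})$ on the rest of one row and one column, and entries $O(1/q)$ elsewhere. Its operator norm is therefore $O(1)$. Applying Lemma \ref{opnorm} to each $G_i$ in \eqref{CG} completes the proof of Proposition \ref{qsum}.

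\section{A mean square bound for twisted $\GL_2$ sums}\label{secmean}

We turn to Proposition \ref{mean}. As in \cite{FKM}, the point is to count the small matrices whose reduction preserves the Fourier transform of $K_1$.

If $K_1$ is proportional to an additive character, each inner sum is $\lesssim1$ by \eqref{Wbound}. If $M(h)\leq D$, the mean square is $\lesssim1$ by orthogonality. We exclude these cases. Then
$$\widehat K_1(z)=q^{-1/2}\sum_{m\in\Fq}K_1(m)e_q(mz)$$
is, up to sign, a trace function modulo $q$ whose sheaf is neither constant nor Artin--Schreier \cite[\S8]{FKM}. Put $\widehat K_1(\infty)=0$ and
$$h_b=\bn(qb/D)h,\qquad P_b=\frac1q\sum_z\widehat K_1(z)\bF(h_b,z)\qquad(0\leq b<D).$$
By \eqref{fexp} the inner sum in the proposition equals $q^{1/2}P_b$. So we must show that
\begin{equation}\label{Pgoal}
\sum_b|P_b|^2\lesssim Dq^{-1/2}+q^{1/6}.
\end{equation}

\subsection{The automorphism group}
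Let $\Aut\subset\SL_2(\Fq)$ be the stabiliser of the geometric isomorphism class of the sheaf of $\widehat K_1$.

Suppose that $\Aut$ contains a non-trivial unipotent element, with fixed point $\rho_0$. In a coordinate sending $\rho_0$ to $\infty$, a translation multiplies the trace function by a constant. Since $q$ is prime, the trace function is then proportional to an additive character, and by Deligne's theorem the sheaf is Artin--Schreier in that coordinate. Hence $\rho_0\neq\infty$, and
\begin{equation}\label{AS}
\widehat K_1(z)=\epsilon\,e_q\big(\mu/(z-\rho_0)\big)\quad(z\neq\rho_0,\infty),\qquad|\epsilon|=1,\ \mu\in\Fq^\times.
\end{equation}
In this case $\Aut$ consists, up to sign, of the unipotent elements fixing $\rho_0$.

Otherwise, the stabiliser in $\Aut$ of a singular point has bounded index, and it is commutative because its commutators are unipotent. So in both cases $\Aut$ has a commutative subgroup of bounded index. Each coset of this subgroup lies in a two-dimensional subspace of $M_2(\Fq)$.

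\subsection{Unipotent matrices}
Fix a compact neighbourhood $\mathcal U$ of $1$ in $\SL_2(\Rr)$. For each $b$ let $\mathcal N_b$ be the set of unipotent matrices
$$\eta=\bn(-qb/D)\gamma\,\bn(qb'/D),\qquad\gamma\in\SL_2(\Zz),\quad0\leq b'<D,$$
such that $\eta\bmod q\in\Aut$ and $h^{-1}\eta h\in\mathcal U\mathcal U^{-1}$. Let $C\in\Zz$ be the lower left entry of such an $\eta$.

If $C=0$, then $\eta=\bn(j/D)$ with $j\ll Dq/M(h)\leq q$. We must have $q\mid j$, because $\rho_0\neq\infty$. This leaves $O(1)$ matrices.

If $C\neq0$, then $\eta=1+C\binom\rho1(1,-\rho)$ with $\rho\in\mathbf Q$. The bound on $h^{-1}\eta h$ gives
$$|C|\ll Q:=|(1,-\rho)h|^{-2}\leq|h_2|^2\leq q^{5/6}.$$
So $q\nmid C$, formula \eqref{AS} holds, and $\rho\equiv\rho_0\pmod q$. For two such matrices, belonging to any values of $b$,
$$D^2\tr\big((\eta-1)(\eta'-1)\big)=-D^2CC'(\rho-\rho')^2$$
is an integer of size $O(D^2)$ which is divisible by $q^2$. It therefore vanishes, so $\rho$ and $Q$ do not depend on $b$ or $\eta$.

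Let $c_b$ be the denominator of $\rho+qb/D$. The upper left entry of $\gamma$ is $1+C(\rho+qb/D)$, so $c_b\mid C$. Call $b$ \emph{exceptional} if $\rho$ exists and $c_b\leq Qq^{-1/6}$. We have shown that
\begin{equation}\label{Nb}
|\mathcal N_b|\ll q^{1/6}\quad\text{if $b$ is not exceptional.}
\end{equation}

\subsection{The exceptional classes}
By the divisor bound, $c_b$ takes $O(q^\eps)$ values. Fix one, say $c\leq Qq^{-1/6}$, and let $c_b=c$. There is an integer $a$ such that
$$\gamma=\bn(a/c)\begin{pmatrix}0&-1/c\\c&0\end{pmatrix}\bn(-\rho-qb/D)\in\SL_2(\Zz),$$
and distinct $b$ give distinct $a\bmod c$. We have $\gamma h_b=\bn(a/c)h^*$, where $h^*$ depends only on $c$ and
$$c^2\leq M(h^*)=qc^2/Q\leq qc.$$
By \eqref{AS}, $\widehat K_1(\gamma^{-1}z)$ is a constant multiple of $e_q(-\mu c^2z)$ outside two points. The invariance of $\bF$ and \eqref{fexp} give
$$|P_b|\lesssim\Big|\sum_{m\equiv-\mu c^2\,(q)}\alpha_m(h^*)e\Big(\frac{am}{cq}\Big)\Big|+\frac1q.$$
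We sum over all $a\bmod c$. By orthogonality and the third bound in \eqref{alpha},
$$\sum_{b:\,c_b=c}|P_b|^2\lesssim c\big(q^{-3/4}+M(h^*)^{-3/4}\big)\ll1.$$
So the exceptional classes are admissible in \eqref{Pgoal}.

\subsection{The remaining classes}
For $g$ in a fundamental domain of $\SL_2(\Zz)\backslash\SL_2(\Rr)$, let $\mathcal S(g)$ be the set of matrices $\delta=\gamma\,\bn(qb/D)$ with $\gamma\in\SL_2(\Zz)$, $b$ not exceptional, and $g\in\delta h\,\mathcal U$. Such a $\delta$ determines $(\gamma,b)$ and is congruent to $\gamma$ modulo $q$. Also $\int|\mathcal S(g)|\,dg\ll D$. Sobolev's inequality on each set $h_b\,\mathcal U$ and the invariance of $\bF$ give
$$\sum_{b\text{ not exceptional}}|P_b|^2\ll\sum_{\mathcal X}\int\sum_{\delta\in\mathcal S(g)}\Big|\frac1q\sum_z\widehat K_1(\delta^{-1}z)\,\mathcal X\bF(g,z)\Big|^2dg,$$
where $\mathcal X$ runs over the monomials of degree at most $2$ in a basis of the Lie algebra.

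The normalised inner product of $\widehat K_1\circ\delta^{-1}$ and $\widehat K_1\circ\delta'^{-1}$ is $O(1)$, and it is $O(q^{-1/2})$ unless $\delta^{-1}\delta'\bmod q\in\Aut$. We bound the Gram matrix by its row sums and use $\mathcal X\bF\lesssim1$. The integrand is then
$$\lesssim q^{-1/2}|\mathcal S(g)|+\max|\mathcal S'|,$$
where $\mathcal S'$ runs over the subsets of $\mathcal S(g)$ whose reduction lies in one left coset of $\Aut$ and in one two-dimensional subspace. It remains to prove that $|\mathcal S'|\ll q^{1/6+\eps}$.

The map $[\delta,\delta']=D\tr(\delta^{-1}\delta')$ extends, through the adjugate, to a symmetric bilinear form on $M_2(\mathbf Q)$. On $\mathcal S'$ it takes integer values of size $O(D)$, and $[\delta,\delta]=2D$. Any three elements of $\mathcal S'$ are dependent modulo $q$. Applying this to the rows and to the columns, we see that every $3\times3$ minor of the matrix $([\delta,\delta'])$ is divisible by $q^2$. These minors are $O(D^3)=o(q^2)$, so they vanish. Thus the form has rank at most $2$ on the span of $\mathcal S'$.

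If the rank is $1$, then $\mathcal S'$ meets at most two classes modulo the radical. If it is $2$, choose $\delta_1,\delta_2\in\mathcal S'$ such that $n=[\delta_1,\delta_2]\neq\pm2D$. The class of $\delta$ is determined by the integers $x_i=[\delta_i,\delta]\ll D$, and the vanishing of the Gram determinant reads
$$Dx_1^2-nx_1x_2+Dx_2^2=D(4D^2-n^2).$$
Both the discriminant and the right-hand side are non-zero, so by the divisor bound in quadratic orders there are $O(q^\eps)$ solutions of this size.

Finally, if $\delta=\gamma\,\bn(qb/D)$ and $\delta'$ lie in the same class, then $\tr(\delta^{-1}\delta')=2$, and hence $\delta^{-1}\delta'\in\mathcal N_b$. By \eqref{Nb} each class has $O(q^{1/6})$ elements. This proves \eqref{Pgoal} and Proposition \ref{mean}, and the proof of Theorem \ref{main} is complete.

\section{The twisted $L$-functions}

We deduce Corollary \ref{cor} by the duality principle of \cite[\S9]{LMS}. Expand $K$ on $\Fq^\times$ in multiplicative characters; the coefficients are $O(1)$. By the convexity bound for each character we may assume that $|s|\leq q^{1/100}$. The trivial character contributes $|s|^{O(1)}$.

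For non-trivial $\chi$, the function $L(\varphi\times f\times\chi,s)$ has conductor $q^6$. Its gamma factors depend only on $\chi(-1)$. Its root number is the sixth power of the normalised Gauss sum, times a constant depending only on $\chi(-1)$. We apply the approximate functional equation \cite[Theorem 5.3]{IK}, sum over the characters of each parity, and make a dyadic partition. This reduces the corollary to bounding $X^{-1/2}S(K_0,X)$, for $\varphi$ or its dual, with $X\leq q^{3+\eps}|s|^3$ and $Z\ll|s|$. Here $K_0(n)$ is one of $1$, $K(\pm n)$ and $K^*(\pm n)$, restricted to $q\nmid n$, where
$$K^*(n)=q^{-1/2}\sum_{x\in\Fq^\times}K(x)\Kl_6(nx)$$
and $\Kl_6$ is the normalised hyper-Kloosterman sum.

The sheaf $\KL_6$ is invertible for middle convolution, and middle convolution differs from convolution with compact supports only by Kummer sheaves \cite{Ka2}. By our hypothesis on $\mcF$, the middle convolution occurring here is not punctual. So $K^*$ is a combination of $O(1)$ trace functions modulo $q$ with bounded coefficients. Theorem \ref{main} now gives $X^{-1/2}S(K_0,X)\ll|s|^{O(1)}q^{4/3+\eps}$, as required.

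\end{document}
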